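\documentclass[oneside,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{theoremLetter}{Theorem}
\renewcommand{\thetheoremLetter}{\Alph{theoremLetter}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}\newcommand{\DD}{\mathbb D}
\newcommand{\cO}{\mathcal O}\newcommand{\cM}{\mathcal M}\newcommand{\cZ}{\mathcal Z}
\newcommand{\cP}{\mathcal P}\newcommand{\cN}{\mathcal N}\newcommand{\cH}{\mathcal H}
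\newcommand{\cY}{\mathcal Y}\newcommand{\cL}{\mathcal L}\newcommand{\cV}{\mathcal V}
\newcommand{\oM}{\overline{\cM}}\newcommand{\vir}{\mathrm{vir}}
\newcommand{\bv}{\mathbf v}\newcommand{\bh}{\mathbf h}
\DeclareMathOperator{\Den}{Den}\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\hgt}{ht}\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\CH}{CH}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ob}{Ob}\DeclareMathOperator{\spe}{sp}

\title[Arithmetic Siegel--Weil in arbitrary signature and co-rank]
{Arithmetic Siegel--Weil in arbitrary signature and co-rank:\\
Unramified non-Archimedean places}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
R.~C.~Chen expressed the heights of Kudla--Rapoport $1$-cycles on unitary
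Shimura varieties of signature $(n-1,1)$ by near-central derivatives of
Eisenstein series. We extend the non-Archimedean part of this formula to
every signature $(a,b)$ and to special cycles of every rank $r\le a$, at
all primes of hyperspecial level. The Shimura varieties are attached to an
imaginary quadratic field and need not be compact.

The geometric side is the virtual degree of the locus where the special
homomorphisms degenerate on Lie algebras. At inert primes we show that this
degree is a universal linear combination of complex volumes, with
coefficients independent of the signature. We then evaluate it in signature
$(n-1,1)$, by descending induction from Chen's theorem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Kudla's program \cite{Kud04} seeks higher-dimensional forms of the
Gross--Zagier formula \cite{GZ86}. One of its predictions is the
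\emph{arithmetic Siegel--Weil formula}, which computes heights of special
cycles from derivatives of Siegel Eisenstein series. For the cycles of Kudla
and Rapoport \cite{KR11,KR14} on unitary Shimura varieties, Chen
\cite{ChenI,ChenII,ChenIII,ChenIV} proved such a formula in signature
$(n-1,1)$, for Hermitian matrices of rank $n-1$. The cycles are then
arithmetic curves. At primes of hyperspecial level, we remove both the
restriction on the signature and the restriction on the rank.

\subsection{Eisenstein series}

As in \cite[Theorem A]{ChenI}, let $F$ be an imaginary quadratic field of
odd discriminant $\Delta$ in which $2$ splits. Let $\eta$ be its quadratic
character. Self-duality and integrality of Hermitian lattices refer to the
trace pairing. Fix integers $a,b\ge1$ and $1\le r\le a$, and put
\[
n=a+b,\qquad d=n-r,\qquad s_0=d/2,\qquad e=(a-r)b+1 .
\]
We call $d$ the \emph{co-rank}.

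Let $\Lambda$ be a non-degenerate Hermitian $\cO_F$-lattice of rank $r$,
let $p\nmid\Delta$, and put $v=v_p(\det\Lambda)$. The normalized Siegel
series $\Den(X,\Lambda_p)$ is a polynomial of degree $v$, or zero if
$\Lambda_p$ is not integral. Its value at $X=(\eta(p)/p)^k$ is the density
of representations of $\Lambda_p$ by a self-dual lattice of rank $r+k$,
divided by the same density for self-dual $\Lambda_p$. The normalized local
Whittaker function of \cite{ChenI} is
\begin{equation}\label{eq:W}
W^*_{\Lambda,p}(s)=p^{v(s+s_0)}\Den\bigl(\eta(p)^dp^{-2s},\Lambda_p\bigr).
\end{equation}
For integral $\Lambda_p$ it is positive at $s_0$, and we set
\[
w_p(\Lambda)=\frac{d}{ds}\Big|_{s=s_0}\log W^*_{\Lambda,p}(s)\in\Q\cdot\log p .
\]
If $\Lambda$ has Gram matrix $T$, we may write $T$ in place of $\Lambda$.
For even $n$, the normalized $U(r,r)$ Eisenstein series of weight $n$ in
\cite{ChenI} has Fourier coefficients
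$E^*_T(y,s)=W^*_{T,\infty}(y,s)\prod_pW^*_{T,p}(s)$. We write
$E^*_{T,f}(s)$ for the product over the finite primes.

\subsection{Arithmetic Siegel--Weil}\label{ssec:intro:ASW}

Let $L$ be a Hermitian lattice of signature $(a,b)$. Let $N$ be the product
of the primes which divide $\Delta$ or at which $L$ is not self-dual. The
associated Shimura variety has a smooth model $\cM$ over $\cO_F[1/N]$. It
classifies pairs $(A_0,A)$, where $A_0$ is a CM elliptic curve and $A$ is a
quasi-polarized abelian scheme with $\cO_F$-action of signature $(a,b)$.
The two eigenspaces of $\Lie A$ give bundles
\[
\cP=(\Lie A_0)^\vee\otimes\Lie^+A,\qquad \cN=\Lie A_0\otimes\Lie^-A
\]
of ranks $a$ and $b$. They are metrized by the polarizations and extend to
a toroidal compactification $\oM$. For $b=1$, the bundle $\cN$ is Chen's
$\mathcal E^\vee$. A \emph{tautological class} is a homogeneous polynomial
over $\Q$ in the Chern classes of $\cP$ and $\cN$.

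For $\Lambda$ positive definite, the special cycle $\cZ(\Lambda)\to\oM$
classifies isometric homomorphisms $x\colon A_0\otimes\Lambda\to A$. It has
a virtual class of dimension $e$, which may have vertical components. The
map $\Lie x\colon\Lambda\otimes\cO\to\cP$ is injective at every point of
characteristic $0$. Hence the Chern classes $c_{a-r+1+j}(\cP)$, for
$0\le j<r$, localize on $\cZ(\Lambda)$ to canonical classes
\[
\xi_{p,j}(\Lambda)\in\CH_{(a-r)(b-1)-j}(\oM_{\F_p});
\]
see Section~\ref{ssec:xi}. For a tautological class $\theta$ of degree
$(a-r)(b-1)$, define
\begin{align*}
\vol_\theta(\Lambda)&=\int_{\cZ(\Lambda)_\C}c_{a-r}(\cP)\,\theta,\\
\Int_p(\Lambda,\theta)&=\Bigl(\deg_{\F_p}\bigl(\theta\cap\xi_{p,0}(\Lambda)\bigr)
-v_p(\det\Lambda)\vol_\theta(\Lambda)\Bigr)\log p .
\end{align*}
Complex fibers are taken along one embedding $F\to\C$. The sum
$\sum_p\Int_p(\Lambda,\theta)$ is our definition of the arithmetic degree
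of $\widehat c_{a-r+1}(\cP)\cdot\widehat\theta$ on $\cZ(\Lambda)$. The term
involving $\det\Lambda$ is the Bott--Chern term: over $\C$, the image of
$\Lie x$ is an orthogonal direct summand of $\cP$ with the constant metric
of $\Lambda$.

\subsection{Results}

\begin{theoremLetter}[Local arithmetic Siegel--Weil]\label{thm:A}
Let $(a,b)$ be any signature, let $1\le r\le a$, and let $\Lambda$ be a
positive definite lattice of rank $r$. For every prime $p\nmid N$ at which
$\Lambda$ is integral, the following hold.
\begin{enumerate}
\item For every tautological class $\theta$ of degree $(a-r)(b-1)$,
\[
\Int_p(\Lambda,\theta)
=-\vol_\theta(\Lambda)\,\frac{d}{ds}\Big|_{s=s_0}\log W^*_{\Lambda,p}(s).
\]
\item For $j>0$, the class $\xi_{p,j}(\Lambda)$ has degree zero against
every tautological class.
\end{enumerate}
\end{theoremLetter}

The range $r\le a$ is the whole range in which $\cZ(\Lambda)$ can have a
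nonempty generic fiber.

\begin{corollary}\label{cor:global}
Suppose that $L$ is self-dual. There is a constant $C_\theta$ such that,
for every positive definite $T$ of size $r$,
\[
\vol_\theta(T)=C_\theta\,E^*_{T,f}(s_0),\qquad
\sum_{p\nmid\Delta}\Int_p(T,\theta)\equiv
-C_\theta\,\frac{d}{ds}\Big|_{s=s_0}E^*_{T,f}(s)
\]
modulo $\sum_{p\mid\Delta}\Q\cdot\log p$. We have $C_\theta\ne0$ for
$\theta=c_1(\cN)^{(a-r)(b-1)}$.
\end{corollary}

Theorem~\ref{thm:A} also governs heights with respect to the line bundle
$\det\cN$. Put
\[
\hgt(\Lambda)=\widehat{\deg}\bigl(\widehat c_1(\cN)^e\mid[\cZ(\Lambda)]^\vir\bigr),
\qquad \vol(\Lambda)=\int_{\cZ(\Lambda)_\C}c_1(\cN)^{e-1}.
\]
As in \cite{ChenI}, the first number is the height of the flat part plus
the degrees of the vertical parts. The metric is singular along the
boundary, and heights are taken in the sense of Yuan--Zhang \cite{YZ}.

\begin{theoremLetter}[Heights]\label{thm:B}
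Suppose $\cZ(\Lambda)_\C\neq\emptyset$. Modulo
$\sum_{p\mid N}\Q\cdot\log p$, the number
\[
\frac{\hgt(\Lambda)}{\vol(\Lambda)}+\frac{eb}{d}\sum_{p\nmid N}w_p(\Lambda)
\]
depends only on $L$ and on the Hermitian space $\Lambda\otimes\Q$.
\end{theoremLetter}

\begin{remark}
For $b=1$ the factor $eb/d$ equals $1$. The case $b=1$, $r=n-1$ of these
theorems is due to Chen, and our proof uses it. We do not treat ramified
primes or Green currents, both of which Chen handles in that case. We do
not determine the constant in Theorem~\ref{thm:B}.
\end{remark}

\subsection{Previous work}

For Shimura curves, the arithmetic Siegel--Weil formula is due to Kudla,
Rapoport and Yang \cite{KRY06}. In signature $(n-1,1)$, the non-Archimedean
formula in co-rank $0$ was proved by Li--Zhang \cite{LZ22} and Li--Liu
\cite{LL22}. Co-rank $1$ is the subject of \cite{ChenI}, the work closest
to ours. That paper names two obstacles in higher co-rank. The cycles meet
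several Newton strata, and a canonical local decomposition of their heights
is needed. The classes $\xi_{p,j}$ supply such a decomposition, and we do
not uniformize the special cycles.

Bruinier--Howard \cite{BH21} computed arithmetic volumes in signature
$(n-1,1)$, together with the heights of certain special divisors. Guo
\cite{Guo26} computed modular heights in that signature over CM fields.
Garcia--Sankaran \cite{GS19} treated the Archimedean terms for compact ball
quotients. Chen--Zhu \cite{CZ26} proved the formula for all coefficients on
a product of two modular curves. Virtual special cycles in general were
constructed by Madapusi \cite{Mad22}. For a function field analogue see
\cite{FYZ24}.

Several ingredients of our proof have precedents. Induction on dimension
through Borcherds products goes back to \cite{BBK07,Hor14,BH21}. The
projective spaces in Section~\ref{sec:inert} are families of Moret-Bailly
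type, and the local geometry there is closely related to that studied by
Helm--Tian--Xiao \cite{HTX17}. Section~\ref{sec:change} is in the spirit of
Maillot--R\"ossler \cite{MR02}, for whom the arithmetic Chern character of
de Rham cohomology accounts for the constants in height formulas.

\subsection{Strategy}

Split primes are handled directly, so suppose that $p$ is inert. If
$\Lie x$ kills a line $l$, then in characteristic $p$ the map $x$ factors
through $B=(A_0\otimes\Lambda)/\alpha_l$, which has signature $(r-1,1)$. We
let $B$ deform without its polarization, and study maps $y\colon B\to A$.
By Grothendieck--Messing theory, the degeneracy locus of $x$ is the scheme
where $p\cdot\Lie^-y=0$. The factor $p$ contributes a special fiber, whose
degree is a complex volume. Where $\Lie^-y=0$, the map $y$ factors through
a further quotient, and we repeat.

This recursion does not see the signature of $A$, and the volumes in it
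depend on the signature only through $d$ and a common constant. So it is
enough to evaluate the result for $b=1$. There Borcherds products reduce us
to co-rank $1$.

\begin{example}
Put $X=(-p)^d$. Up to the common constant, Theorem~\ref{thm:A}(1) says that
$\theta\cap\xi_{p,0}$ has degree $(v-X\partial_X)\Den(X,\Lambda_p)$. Take
$\Lambda_p=\mathrm{diag}(p,p)$, so that $\Den=1+(p-1)X+X^2$. The lines $l$
form a $\PP^1$. The first step of the recursion contributes $(1-p)(1-X)$,
and the second contributes $1$ for each of the $p+1$ self-dual overlattices
of $\Lambda_p$. The total is $2+(p-1)X$, as predicted.
\end{example}

\subsection{Outline}

Sections~\ref{sec:virtual} and \ref{sec:numbers} set up the intersection
numbers. Section~\ref{sec:split} treats split primes.
Section~\ref{sec:inert} contains the recursion at inert primes, and is the
main part of the paper. Section~\ref{sec:change} compares the classes
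$\xi_{p,j}$ with heights. Section~\ref{sec:ball} treats signature
$(n-1,1)$, and Section~\ref{sec:proofs} completes the proofs.

\section{Conventions on virtual classes}\label{sec:virtual}

Chow groups have rational coefficients. Let $Y\to Y'$ be an unramified
morphism of finite type, with $Y'$ regular and excellent. Let $\Ob$ be a
vector bundle on $Y$ whose dual surjects onto the conormal sheaf.
Intersecting the normal cone with the zero section of $\Ob$ defines
$[Y]^\vir$. We use three properties. For intersection theory over a regular
base see \cite[Chapter 20]{Ful98}.

\begin{enumerate}
\item[(V1)] The class $[Y]^\vir$ is the part of $c(\Ob)\cap s(Y,Y')$ of the
expected dimension (\cite[Proposition 6.1]{Ful98}, \cite{Sie04}). So it
depends only on $Y\to Y'$ and the Chern classes of $\Ob$. It commutes with
flat pullback and with Gysin pullback along regular immersions.

\item[(V2)] Let $\sigma$ be a section of a bundle $\cV$ of rank $k$ on $Y$,
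with zero scheme $Z(\sigma)$. The localized top Chern class
$[Z(\sigma)]^\vir:=c_k^{\mathrm{loc}}(\sigma)\cap[Y]^\vir$ is given by the
formula in (V1) for the bundle $\Ob\oplus\cV$.

\item[(V3)] Let $\spe$ be the Gysin map to the locus $p=0$. It kills
vertical classes, so it factors through the generic fiber. If $Z(\sigma)$
is supported in characteristic $p$, then
\[
[Z(p\sigma)]^\vir=[Z(\sigma)]^\vir+\spe\bigl(c_{k-1}(\cV)\cap[Y]^\vir\bigr)
\quad\text{in }\CH_*(Y_{\F_p}).
\]
\end{enumerate}

For (V2), our schemes $Y'$ are quasi-projective over an affine scheme. By
Jouanolou's device there is an affine scheme which is a vector bundle
torsor over $Y'$, and pulling back to it does not change Chow groups. There
the map from $\cV^\vee$ to the conormal sheaf of $Z(\sigma)$ in $Y$ lifts
to the conormal sheaf in $Y'$. This gives a compatible triple of
obstruction theories, and virtual pullbacks compose for such triples
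\cite{Man12}.

It is enough to check (V3) on an integral scheme in place of $[Y]^\vir$. On
a vertical one, both sides equal $c_k(\cV)$. On a horizontal one, blow up
so that $\sigma$ generates a subbundle $\cO(D)\subseteq\cV$, with $D$
vertical. The localized class is then $D\cdot c_{k-1}(\cV/\cO(D))$.
Replacing $\sigma$ by $p\sigma$ adds $\mathrm{div}(p)$ to $D$, and
$\mathrm{div}(p)\cdot D=0$. This proves (V3).

\section{Arithmetic intersection numbers}\label{sec:numbers}

\subsection{Integral models}

Fix $p\nmid N$ and put $V=L\otimes\Q$. In the moduli problem for $\cM$, the
Hermitian lattice $\Hom_{\cO_F}(T_\ell A_0,T_\ell A)$ is required to be
isomorphic to $L_\ell$ for every $\ell$ invertible on the base. The
quasi-polarization of $A$ is principal at $p$.

We work over $\cO_{F,(p)}$ and add a neat level structure prime to $p$. All
degrees are divided by the degree of this cover. By
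\cite[Theorems 6.4.1.1 and 7.3.3.4]{Lan13} there is a smooth projective
toroidal compactification $\oM$, over which $A$ extends to a semi-abelian
scheme $G$. The bundles $\cP$ and $\cN$ are extended using $\Lie G$.
Heights over $\cO_{F,(p)}$ take values in
\[
\R_p=\R\Big/\sum_{\ell\ne p}\Q\cdot\log\ell .
\]

\subsection{Schemes of homomorphisms}\label{ssec:Hom}

Let $B\to S$ be an abelian scheme with $\cO_F$-action and a compatible
quasi-polarization $\lambda$. Its covariant Dieudonn\'e crystal has
eigenspaces $\DD^\pm(B)$, with Hodge sequences
\[
0\to\Fil^\pm B\to\DD^\pm(B)\to\Lie^\pm B\to0 .
\]
Let $\Hom_\lambda(B,G)\to S\times\oM$ classify the $\cO_F$-linear maps
$y\colon B\to G$ which pull the quasi-polarization back to $\lambda$. At
the boundary, this refers to the associated biextension of $G\times G$.

This scheme is finite and unramified over $S\times\oM$. It is unramified by
rigidity. It satisfies the valuative criterion by \cite[I.2.7]{FC90}. It is
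of finite type because, on each boundary stratum, $y$ is determined by its
composite with the projection to the abelian part of $G$.

The obstruction to deforming $y$ lies in the $\cO_F$-linear part of
$H^1(B,\cO_B)\otimes\Lie G$, which is
\begin{equation}\label{eq:Ob}
\Ob=\Hom(\Fil^+B,\Lie^+G)\oplus\Hom(\Fil^-B,\Lie^-G).
\end{equation}
In characteristic $0$, the interior of $\Hom_\lambda(B,G)$ is smooth over
$S$, since $A$ is isogenous to the product of $B$ and a complement. In the
formal charts at the boundary, $G$ is pulled back from the base of a smooth
torus embedding, and therefore so is $\Hom_\lambda(B,G)$. So in
characteristic $0$ the whole scheme is smooth over $S$, with relative
normal crossings boundary.

\subsection{Degeneracy classes}\label{ssec:xi}

The Hermitian form on $\Lambda$ defines a quasi-polarization $\lambda$ of
$A_0\otimes\Lambda$. Set $\cZ(\Lambda)=\Hom_\lambda(A_0\otimes\Lambda,G)$,
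with the virtual class given by \eqref{eq:Ob}. For $b=1$ this class is the
refined product of the divisors attached to a basis of $\Lambda_{(p)}$, so
on $\cM$ it is the class used in \cite{ChenI}.

Let $\PP(\Lambda)$ be the space of lines $l\subseteq\Lambda\otimes\cO$,
with hyperplane class $h$. On $\cZ(\Lambda)\times\PP(\Lambda)$, the
restriction of $\Lie x$ to $l$ is a section $\sigma_\Lambda$ of
$\Hom(l,\cP)$. It has no zeros in characteristic $0$. We define
$\xi_{p,j}(\Lambda)$ to be the pushforward of
$h^j\cap[Z(\sigma_\Lambda)]^\vir$ to $\oM_{\F_p}$. Since
$h^jc_a(\cP(1))$ pushes forward to $c_{a-r+1+j}(\cP)$, this refines
$c_{a-r+1+j}(\cP)\cap[\cZ(\Lambda)]^\vir$.

\subsection{Complex volumes}

Fix $A_0$ over $\C$. Let $(B,\lambda)$ over $\C$ have signature
$(r-\epsilon,\epsilon)$, with $\epsilon\in\{0,1\}$. Let
$\Gamma=\Hom_{\cO_F}(H_1(A_0),H_1(B))$ be its Hermitian lattice. The
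interior of $\Hom_\lambda(B,G)$ is a union of Shimura varieties for the
unitary group $H$ of the orthogonal complement of $\Gamma$ in $V$. Their
compact dual is the Grassmannian $\Gr(b-\epsilon,d)$. Up to trivial
summands, $\cN^\vee$ and $\cP$ correspond to its tautological subbundle and
quotient. For every tautological class $Q$,
\begin{equation}\label{eq:mass}
\int_{\Hom_\lambda(B,G)}Q
=(-1)^{(b-\epsilon)(d-b+\epsilon)}\int_{\Gr(b-\epsilon,d)}Q\;\cdot\;
c\,|\det\Gamma|^d\prod_\ell\alpha_\ell(\Gamma,L).
\end{equation}
Here $\alpha_\ell$ is the representation density, and $c>0$ depends only on
$L$ and $r$.

This is Hirzebruch--Mumford proportionality \cite{Mum77} combined with
Siegel's mass formula. To see that $c$ is independent of $\epsilon$, factor
a gauge form on $U(V)$ into one on $H$ and one on the variety of embeddings
$\Gamma\to V$. The Tamagawa number of $H$ is $2$, and the finite places
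give $\prod_\ell\alpha_\ell$. Proportionality divides by the volume of the
compact form of $H$. That volume is a constant times $|\det\Gamma|^{-d}$,
whatever the signature.

\begin{lemma}\label{lem:vol}
Let $p$ be inert, put $X=(-p)^d$, and let $\theta$ have degree
$(a-r)(b-1)$. Fix the lattice $\Lambda^p=\Lambda\otimes\widehat\Z^p$. There
is a constant $C=C(\cM,\theta,\Lambda^p)$ such that, whenever
$\Gamma\otimes\widehat\Z^p\cong\Lambda^p$,
\[
C\cdot\Den(X,\Gamma_p)=
\begin{cases}
\int_{\Hom_\lambda(B,G)}c_{a-r}(\cP)\,\theta&\text{if }\epsilon=0,\\[2pt]
\int_{\Hom_\lambda(B,G)}c_{b-1}(\cN)\,\theta&\text{if }\epsilon=1 .
\end{cases}
\]
\end{lemma}

\begin{proof}
On $\Gr(b,d)$, the class $c_{a-r}(\cP)$ is represented by the subspaces
containing a fixed line. On $\Gr(b-1,d)$, the class $c_{b-1}(\cN)$ is
represented by the subspaces of a fixed hyperplane. So both Grassmannian
integrals equal $\int_{\Gr(b-1,d-1)}\theta$. The two signs in
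\eqref{eq:mass} differ by $(-1)^{d+1}$.

Put $v=v_p(\det\Gamma)$. The factor at $p$ in \eqref{eq:mass} is a constant
times
\[
p^{dv}\Den(X^{-1},\Gamma_p)=(-1)^{(d+1)v}\Den(X,\Gamma_p),
\]
by the functional equation
$\Den(X,\Gamma_p)=(-X)^v\Den(X^{-1},\Gamma_p)$ of \cite[\S3]{LZ22}. By the
product formula for Hermitian spaces, changing $\epsilon$ changes the
parity of $v$. So the signs cancel.
\end{proof}

\section{Split primes}\label{sec:split}

\begin{proposition}\label{prop:split}
Theorem~\ref{thm:A} holds if $p$ splits in $F$.
\end{proposition}

\begin{proof}
Complete at a place of $F$ over $p$. Let $\mathfrak p$ be the prime for
which $A_0[\mathfrak p^\infty]$ is multiplicative. At a point of
$\cZ(\Lambda)$ of characteristic $p$, let $\Lambda'\supseteq\Lambda$ be the
largest overlattice of $\mathfrak p$-power index to which $x$ extends.
Homomorphisms from $\mu_{p^\infty}$ deform uniquely. Hence $\Lambda'$ is
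constant on each connected component, and on the generic fiber it is the
saturation of $\Lambda$ at $\mathfrak p$.

The extension $x'$ is injective on
$(A_0\otimes\Lambda')[\mathfrak p]\cong\mu_p^r$, so $\Lie x'$ embeds a
trivial subbundle in $\cP$. The inclusion $\Lambda\to\Lambda'$ gives a
section of $\Hom(l,\Lambda'\otimes\cO)$ on $\PP(\Lambda)$. Its localized
top Chern class is a $0$-cycle of degree
$k=\mathrm{length}(\Lambda'/\Lambda)$. Therefore this component contributes
zero to $\xi_{p,j}$ for $j>0$. To $\xi_{p,0}$ it contributes $k$ times the
specialization of $c_{a-r}(\cP)\cap[\cZ(\Lambda)]^\vir$.

It remains to average $k$. An embedding $\Lambda_p\to L_p$ is a pair of
integral matrices $x_1,x_2$ of sizes $n\times r$ and $r\times n$ with
$x_2x_1=T$, where $T$ is a Gram matrix. Write $x_1=x_0u$ with $x_0$
primitive, so that the coset of $u$ corresponds to $\Lambda'$. The measure
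of the pairs with this coset is proportional to
$|\det u|_p^{\,n-r}=p^{-dk}$ if $Tu^{-1}$ is integral, and is zero
otherwise. Thus $\Den(X,\Lambda_p)=\sum_{\Lambda'}X^k$. By the mass
formula, the average of $k$ weighted by volume is $X\partial_X\log\Den$ at
$X=p^{-d}$. Adding the two places over $p$ gives
\[
\Int_p(\Lambda,\theta)
=\vol_\theta(\Lambda)\,(2X\partial_X\log\Den-v)\log p .
\]
By \eqref{eq:W}, this is $-\vol_\theta(\Lambda)\,w_p(\Lambda)$.
\end{proof}

\section{Inert primes: independence of the signature}\label{sec:inert}

Let $p$ be inert, hence odd. Work over $\breve\Z_p=W(\overline\F_p)$. Fix
$A_0$, a trivialization of $\Lie A_0$, and the lattice $\Lambda^p$. All
lattices and abelian varieties of rank $r$ in this section have
prime-to-$p$ Hermitian lattice $\Lambda^p$. Write $\val$ for $v_p(\det)$.
For a quasi-polarization $\lambda$, define $\val\lambda$ so that the
$p$-part of $\deg\lambda$ is $p^{2\val\lambda}$. Put
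\[
\delta(\Lambda)=\deg_{\overline\F_p}\bigl(\theta\cap\xi_{p,0}(\Lambda)\bigr).
\]

\begin{theorem}\label{thm:universal}
Consider finitely many pairs $(\cM_i,\theta_i)$, of arbitrary signatures
$(a_i,b_i)$ with $a_i\ge r$ and $b_i\geq 1$. Let $C_i$, $X_i$ and
$\delta_i$ be the associated quantities. Suppose that rational numbers
$\mu_i$ satisfy
\[
\sum_i\mu_iC_i\Den(X_i,\Gamma_p)=0
\]
for all $\Gamma_p$ of rank $r$ with $\val\Gamma_p\le v$. Then
$\sum_i\mu_i\delta_i(\Lambda)=0$ whenever $\val\Lambda\le v$.
\end{theorem}

\subsection{Families of signature \texorpdfstring{$(r-1,1)$}{(r-1,1)}}

A \emph{point} is a pair $(B,\lambda)$ over an algebraically closed field
$\kappa\supseteq\overline\F_p$, with $B$ of signature $(r-1,1)$ and
$\lambda$ a $p$-integral quasi-polarization. Let $R_B$ be the universal
deformation ring of $B$ with its $\cO_F$-action, but without $\lambda$. It
is a power series ring over $W(\kappa)$ in $2(r-1)$ variables.

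A \emph{family} consists of the following data.
\begin{itemize}
\item An excellent, $p$-adically complete, flat $\breve\Z_p$-algebra $R$,
with $R/p$ regular.
\item A $p$-divisible group over $R$ with $\cO_F$-action.
\item A closed subscheme $S\subseteq\Spec R$, and a pair $(B,\lambda)$ over
$S$ as above, with the given $p$-divisible group.
\end{itemize}
We require $S$ to be the full locus to which $\lambda$ deforms. That is,
the obstruction to deforming $\lambda$ generates the conormal sheaf of $S$.

A formal abelian scheme with a quasi-polarization on its reduction gives a
family. Take for $S$ the locus where $\lambda$ lifts $p$-integrally, over
which $B$ is algebraizable. In particular $R_B$ carries a family. Families
can be pulled back. All pullbacks below are composites of flat maps and
regular immersions, so (V1) applies to them.

Given a family, put $\cY=\Hom_\lambda(B,G)$, with projection
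$\pi\colon\cY\to S$. If $y$ deforms, then so does $\lambda$. By
Serre--Tate theory, \eqref{eq:Ob} is therefore an obstruction bundle for
$\cY\to\Spec R\times\oM$. It has rank $a+(r-1)b$. Consider the section
\[
\rho=\Lie^-y\quad\text{of}\quad\Hom(\Lie^-B,\cN),
\]
which has no zeros in characteristic $0$. Define
\[
\bv=\pi_*\bigl(\theta\cap[Z(\rho)]^\vir\bigr),\qquad
\bh=\spe\,\pi_*\bigl(\theta\,c_{b-1}(\cN)\cap[\cY]^\vir\bigr).
\]
These lie in $\CH_*(S_{\F_p})$. A dimension count shows that they have
codimension $r-1$ in $\Spec R/p$. They commute with pullback of families.

\begin{lemma}\label{lem:h}
We have $\pi_*(\theta\cap[Z(p\rho)]^\vir)=\bv+\bh$. Moreover
\[
\bh=C\sum_\Gamma\Den(X,\Gamma_p)\,z_\Gamma ,
\]
where $\Gamma$ runs over the lattices of the connected components of
$S_\Q$, so that $\val\Gamma=\val\lambda$. The classes $z_\Gamma$ depend only
on the family.
\end{lemma}

\begin{proof}
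In characteristic $0$ the map $\pi$ is smooth, of relative dimension
$(a-r+1)(b-1)$. Passing from the obstruction for $y$ to the obstruction for
$\lambda$ gives a surjection $\Ob\to\Hom(\Fil^+B,\Lie^+B)$ there. Its
kernel contains the normal bundle of $\cY$ in $S\times\oM$, and has the
same rank, so the two are equal. By (V1),
$[\cY_\Q]^\vir=\pi^*[S_\Q]^\vir$, where the last class is formed with
$\Hom(\Fil^+B,\Lie^+B)$. The second claim now follows from
Lemma~\ref{lem:vol}, with $z_\Gamma$ the specialization of a component of
$[S_\Q]^\vir$.

For the first claim apply (V3), and expand
$c_{b-1}(\Hom(\Lie^-B,\cN))$. The terms other than $c_{b-1}(\cN)$ have too
small a degree along the fibers of $\pi$, so they push forward to zero.
\end{proof}

\subsection{A dimension bound}

\begin{lemma}\label{lem:dim}
In the family over $R_B$, the subscheme $S_{\F_p}$ has codimension at least
$r-1$ in $\Spec R_B/p$.
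\end{lemma}

\begin{proof}
The scheme $S_{\F_p}$ is a completion of the moduli stack of points of the
given degree. So we must show that every point is defined over a field of
transcendence degree at most $r-1$ over $\F_p$.

Consider the operator $V^{-1}F$ on one eigenspace of the isocrystal of $B$.
Its Hodge polygon is bounded by $(1,0,\dots,0,-1)$, and its Newton polygon
is symmetric. So either all slopes are $0$, or the slopes are
$1/k,0,-1/k$ with multiplicities $k,r-2k,k$.

The unpolarized Rapoport--Zink space of $B$ belongs to the group
$\mathrm{Res}_{F_p/\Q_p}\mathrm{GL}_r$. Its reduced subscheme has dimension
$\langle\varrho,\mu-\nu\rangle-\frac12\mathrm{def}$ by \cite{Ham15}. Here
$\varrho$ is the half sum of the positive roots, and $\mu$, $\nu$ and
$\mathrm{def}$ are the Hodge point, Newton point and defect. In the first
case the dimension is $r-1$. Then $B$ is isogenous to $A_0^r$, and we are
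done. In the second case it is
\[
(r-1)-(r-k)-(k-1)=0 .
\]
The transcendence degree is then unchanged by $p$-power isogenies which
preserve the signature.

In the second case, keep a lattice of the required type in the part of
slope $1/k$, and take its dual in the part of slope $-1/k$. In the part of
slope $0$, take the lattice given by a maximal integral Hermitian lattice.
This gives an isogenous point with $\val\lambda\le1$. Such points form a
stack of dimension $r-1$, which is smooth for $\val\lambda=0$ and is the
fiber of a semistable stack for $\val\lambda=1$ \cite[\S5]{RSZ18}.
\end{proof}

Suppose that $S_{\F_p}$ has codimension at least $r-1$ in some family. Then
$\bv$ is an actual cycle, a combination of components of $S_{\F_p}$. We
have the following principle.
\begin{itemize}
\item[$(*)$] Let $(B,\lambda)$ be the geometric point over a generic point
$\gamma$ of $S_{\F_p}$. If $\bv=0$ over $R_B$, then $\gamma$ has
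multiplicity zero in $\bv$.
\end{itemize}
To see this, choose a complete flat local extension $R'$ of $R_\gamma$,
whose maximal ideal is generated by that of $R_\gamma$ and whose residue
field is algebraically closed. The multiplicity can be computed over $R'$.
The family over $R'$ is a pullback of the family over $R_B$.

\subsection{Three isogenies}

The $p$-th power operation on $\Lie B$ gives a map
\[
\beta\colon(\Lie^-B)^{\otimes p}\to\Lie^+B
\]
over $R/p$. Recall that finite flat subgroups of height one correspond to
subbundles of the Lie algebra stable under this operation. A homomorphism
kills such a subgroup exactly when it kills the subbundle.

We need a device for lifting projective families. Let
$J\to\PP^{r-1}_{W(\kappa)}$ be an affine vector bundle torsor, and let
$R_J$ be the $p$-adic completion of its coordinate ring. Then
$\CH^*(\Spec R_J/p)=\CH^*(\PP^{r-1}_\kappa)$, so classes of codimension
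$r-1$ have a degree. Since $J$ is affine, an abelian scheme with
$\cO_F$-action over $\PP^{r-1}_\kappa$ lifts to a formal abelian scheme
over $R_J$, for any lift of its Hodge filtration.

For the same reason, it extends to $R_J[[t_1,\dots,t_m]]$ so as to be
versal at every closed point. We call this extension a \emph{hull}. The
completed local rings of a hull at closed points are formally smooth over
the rings $R_B$. So the bound of Lemma~\ref{lem:dim} holds on a hull.

\begin{lemma}\label{lem:three}
\begin{enumerate}
\item Over $\PP(\Lambda)_{\overline\F_p}$, let
$B=(A_0\otimes\Lambda)/\alpha_l$, where $\alpha_l$ is the subgroup of height
one with Lie algebra $l$. Lift $B$ to $R_J$ with $\Fil^+B=l$. Then
$\val\lambda=\val\Lambda-1$ and $\delta(\Lambda)=\deg(\bv+\bh)$.

\item Let $(B,\lambda)$ be a point with $\beta\ne0$. There is a second
family $(B',\lambda')$ over $R_B$, with $\val\lambda'=\val\lambda-2$, such
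that $\bv=\bv'+\bh'$.

\item Over $\PP^{r-1}_\kappa$, let $B\to A_0\otimes\Lambda$ be the family of
all isogenies with kernel $\alpha_p$. It is dual to the family in
\textup{(1)} for the dual of $A_0\otimes\Lambda$. Lift it to $R_J$. Then
$\val\lambda=\val\Lambda+1$ and
\[
\deg\bv=(-p)^{r-1}\bigl(\delta(\Lambda)+r\,C\Den(X,\Lambda_p)\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In each case we identify two schemes which are unramified over the same
base, and on which $p$ is nilpotent. We first identify them modulo $p$. It
is then enough to compare the conditions for lifting a point from $R'/p$ to
$R'$, for Artinian local rings $R'$. The ideal $(p)$ has nilpotent divided
powers. By Serre--Tate and Grothendieck--Messing theory \cite{Mes72}, a
homomorphism to $G$ lifts exactly when its crystal respects the Hodge
filtrations.

(1) We have $\DD^+(B)=\DD^+(A_0\otimes\Lambda)=\Lambda\otimes\cO$, and
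$\Fil^+B=l$ modulo $p$. The module $\DD^-(A_0\otimes\Lambda)$ equals its
own $\Fil^-$, and it has colength one in $\DD^-(B)$. So its image is
\begin{equation}\label{eq:image}
\Fil^-B+p\,\DD^-(B).
\end{equation}
Modulo $p$, the map $\Lie x$ kills $l$ exactly when $x$ factors through
some $y\colon B\to G$. By \eqref{eq:image}, $x$ lifts exactly when
$\DD(y)$ respects $\Fil^-$ and the induced map $\rho$ satisfies $p\rho=0$.
The lift kills $l$ on Lie algebras exactly when $\DD(y)$ respects
$\Fil^+$. Hence the pullback of $Z(\sigma_\Lambda)$ to $R_J$ is $Z(p\rho)$.

In $K$-theory, the two obstruction bundles are
\[
\Hom(l,\cP)+\Hom(\DD^-(A_0\otimes\Lambda),\cN)
\quad\text{and}\quad
\Hom(l,\cP)+\Hom(\DD^-(B),\cN).
\]
These agree modulo $p$, because the map between the two modules $\DD^-$
then has isomorphic kernel and cokernel. Apply (V1), (V2) and
Lemma~\ref{lem:h}.

(2) Over $R_B/p$, the subbundle $\Lie^-B\oplus\mathrm{im}\,\beta$ is the Lie
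algebra of an $\cO_F$-stable subgroup of height one and order $p^2$. Let
$B'$ be the quotient. It has signature $(r-1,1)$. Since $\Lie y$ commutes
with $p$-th powers, $y$ factors through some $y'\colon B'\to G$ modulo $p$
exactly when $\rho=0$.

At the closed point, the Dieudonn\'e modules satisfy
\[
M'^+=V^{-1}M^-,\qquad M'^-=M^-+FM'^+ .
\]
Thus $VM'^-=VM^-+pM'^+$, which says that $\Fil^+B\to\Fil^+B'$ is an
isomorphism modulo $p$. Lift $B'$ to $R_B$ by taking $\Fil^+B'$ to be the
image of $\Fil^+B$, and lifting $\Fil^-B'$ arbitrarily.

The map $\Lie^-B\to\Lie^-B'$ is zero over $R_B/p$, and $\DD^-(B)$ has
colength one in $\DD^-(B')$. So its image is $\Fil^-B'+p\,\DD^-(B')$. Now
$y$ lifts with $\rho=0$ exactly when $\DD(y)$ respects $\Fil^+$ and sends
all of $\DD^-(B)$ into $\Fil^-G$. This holds exactly when $y'$ lifts with
$p\rho'=0$. Hence $Z(\rho)=Z(p\rho')$. The obstruction bundles agree
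because $R_B$ is local. Apply Lemma~\ref{lem:h}.

(3) Dually to (1), we have $\DD^-(B)=\DD^-(A_0\otimes\Lambda)$, and
$\DD^+(B)$ has colength one in $\Lambda\otimes\cO$. The kernel of this
inclusion modulo $p$ is $\Fil^+B$. So its restriction to $\Fil^+B$ is
$p\cdot\jmath$, where $\jmath\colon\Fil^+B\to\Lambda\otimes\cO$ is a line
subbundle. We also regard $\jmath$ as a map $\Spec R_J\to\PP(\Lambda)$.

The kernel of the isogeny has Lie algebra $\Lie^-B$. So modulo $p$, the
condition $\rho=0$ says that $y$ comes from some
$x\colon A_0\otimes\Lambda\to G$. The map $y$ lifts with $\rho=0$ exactly
when $x$ lifts and $p\cdot\Lie x\circ\jmath=0$. Hence $Z(\rho)$ is the
subscheme $Z(p\,\jmath^*\sigma_\Lambda)$ of $\cZ(\Lambda)\times\Spec R_J$,
with the same obstruction class.

Apply (V3). The term of $c_{a-1}(\cP(1))$ which survives pushforward is
$r\,h^{r-1}c_{a-r}(\cP)$. By Lemma~\ref{lem:vol} we get
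\[
\bv=\bigl(\delta(\Lambda)+r\,C\Den(X,\Lambda_p)\bigr)\,\jmath^*h^{r-1}.
\]
In the family of (1), the bundles $\Fil^+$, $\Lie^-$ and $\Fil^-$ are $l$,
$l^{\otimes p}$ and $\mathrm{Fr}^*(\cO^r/l)$. By duality, in the present
family we have
\begin{equation}\label{eq:bundles}
\Lie^-B=\cO(1),\qquad \Fil^+B=\cO(p),\qquad
\Lie^+B=\mathrm{Fr}^*\bigl(\Omega^1(1)\bigr)
\end{equation}
on $\PP^{r-1}_\kappa$. So $\jmath^*h^{r-1}$ has degree $(-p)^{r-1}$.
\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
The families in Lemma~\ref{lem:three} do not depend on $\cM$ or $\theta$.
In this proof, write $\delta$, $\bv$ and $\bh$ for the linear combinations
with coefficients $\mu_i$. By Lemma~\ref{lem:h}, we have $\bh=0$ in every
family with $\val\lambda\le v$. We prove the following by induction on
$w\le v$.
\begin{itemize}
\item[(a)] $\delta(\Lambda)=0$ if $\val\Lambda=w$.
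\item[(b)] $\bv=0$ over $R_B$, for every point with $\val\lambda=w$.
\end{itemize}
For $w<0$ all the schemes involved are empty.

For (a), take a hull of the family in Lemma~\ref{lem:three}(1). By $(*)$
and (b) for $w-1$, we have $\bv=0$ on the hull. Restricting to $R_J$ gives
$\delta(\Lambda)=0$.

For (b), suppose first that $\beta\ne0$. In Lemma~\ref{lem:three}(2), the
family $B'$ has empty $S'$ or is pulled back from the deformation ring of a
point of valuation $w-2$. So $\bv'=0$, and hence $\bv=0$.

Now suppose that $\beta=0$ at our point. Let $D\subseteq\Spec R_B/p$ be the
zero scheme of $\beta$. Over $D$, the bundle $\Lie^-B$ is the Lie algebra
of a subgroup $\alpha_p$. The quotient has signature $(r,0)$, so it is a
constant abelian scheme $A_0\otimes\Lambda$, with $\val\Lambda=w-1$. Thus
$D$ is a completion of the space $\PP^{r-1}_\kappa$ in
Lemma~\ref{lem:three}(3). In particular it is regular of codimension $r-1$.

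Take a hull of the family in Lemma~\ref{lem:three}(3), and let
$\widetilde D$ be the zero scheme of $\beta$ on it. This scheme is regular
of codimension $r-1$. It contains the connected subscheme $\Spec R_J/p$,
which contains all closed points. So it is irreducible. By $(*)$ and the
case $\beta\ne0$, we have $\bv=u[\widetilde D]$ on the hull, for some
$u\in\Q$.

The class of $\widetilde D$ is the top Chern class of
$\Hom((\Lie^-B)^{\otimes p},\Lie^+B)$. By \eqref{eq:bundles}, this bundle
restricts to $\mathrm{Fr}^*\Omega^1$ on $\PP^{r-1}_\kappa$. Restricting
$\bv$ to $R_J$ therefore gives
\[
\deg\bv=u\cdot r(-p)^{r-1}.
\]
The left side vanishes by Lemma~\ref{lem:three}(3), the hypothesis, and (a)
for $w-1$. So $u=0$. A completed local ring of the hull is faithfully flat
over $R_B$, and (b) follows.
\end{proof}

\begin{corollary}\label{cor:small}
Theorem~\ref{thm:A}(2) holds at inert primes. For integral $\Lambda$, we
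have $\delta(\Lambda)=0$ if $\val\Lambda=0$, and $\delta(\Lambda)=C$ if
$\val\Lambda=1$.
\end{corollary}

\begin{proof}
Run the proof of Lemma~\ref{lem:three}(1) with $\theta$ of degree
$(a-r)(b-1)-j$, where $j>0$. The specialization term vanishes for degree
reasons. The class $\bv$ has codimension $r-1-j$, so it vanishes on a hull
by Lemma~\ref{lem:dim}. Hence $\theta\cap[Z(\sigma_\Lambda)]^\vir$ pushes
forward to zero on $\PP(\Lambda)_{\overline\F_p}$. This proves the first
claim.

If $\val\Lambda=0$, then $S$ is empty in Lemma~\ref{lem:three}(1). If
$\val\Lambda=1$, then $\lambda$ is principal at $p$. So $\rho$ has no zeros
and $\bv=0$. The scheme $S$ is locally cut out by $r-1$ equations, and
$S_{\F_p}$ is the fiber of $J$ over one reduced point, the radical of
$\Lambda/p\Lambda$. So $S$ is flat, of the expected codimension, and
$\deg\bh=C$.
\end{proof}

\section{Local change of heights}\label{sec:change}

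Here $p\nmid N$ may be split or inert. Put $\cH=\cP\oplus\cN^\vee$. Up to a
twist, this is the associated graded of an eigenspace of the de Rham
homology of $A$. Let $I$ be the ideal of tautological classes generated by
the $\ch_j(\cH)$ with $j\ge1$. Classes in $I$ vanish in the cohomology of
$\oM_\C$, because their Chern forms vanish \cite{Mum77}. By smooth proper
base change, they are numerically trivial on $\oM_{\F_p}$.

Let $Y$ be a smooth projective variety of dimension $e-1$ over a number
field, with maps $g_1,g_2\colon Y\to\oM$ which meet the interior. Assume
that the two maps have the same $A_0$. Assume also that $g_1^*G$ and
$g_2^*G$ are related by an $\cO_F$-linear quasi-isogeny preserving the
quasi-polarizations. This identifies the pullbacks of $\cP$, and those of
$\cN$. Give these bundles smooth metrics, and extend $g_1$ and $g_2$ to a
normal projective model $\mathfrak Y$ of $Y$.

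For $Q$ tautological of degree $e$, let $\partial Q\in\R_p$ be the
difference of the arithmetic degrees of $g_2^*\widehat Q$ and
$g_1^*\widehat Q$. It is the degree of a vertical $0$-cycle, and does not
depend on the metrics.

\begin{lemma}\label{lem:isogeny}
If $Q\in I$, then $\partial Q=0$.
\end{lemma}

\begin{proof}
We may take $Q=\ch_j(\cH)Q'$. The change in $Q'$ is a vertical class, and
$\ch_j(\cH)$ is numerically trivial on it. It remains to multiply the
change in $\ch_j(\cH)$ by $g_2^*Q'$.

After an alteration, the $p$-part of the quasi-isogeny is a composite of
isogenies $\phi\colon G_1\to G_2$ and their inverses, each with constant
generic kernel $\cO_F/\mathfrak p$ for some $\mathfrak p\mid p$. By
Gabber's lemma \cite{Del85}, we may assume that all intermediate abelian
varieties extend to semi-abelian schemes over $\mathfrak Y$. The change in
$\cH^\vee$ under $\phi$ is one eigenspace of the sum of the complexes
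\[
[\omega_{G_2}\to\omega_{G_1}]\quad\text{and}\quad
[\Lie G_2^\vee\to\Lie G_1^\vee].
\]

Over the interior, these are the co-Lie complex of $K=\ker\phi$ and the Lie
complex of its Cartier dual. The same holds at the boundary, after
extending $K$. Indeed, near a boundary point the $p$-torsion has a weight
filtration with a multiplicative, a finite flat and an \'etale graded
piece. Since $K$ is generically simple, it either lies in the finite part
of $G_1$ or embeds in the \'etale piece. In the second case $K$ is constant
and $\phi$ is \'etale, and we extend $K$ as a constant group. The same
dichotomy applies to $\phi^\vee$.

By the classification of Oort--Tate and Raynaud \cite{OT70,Ray74}, the two
complexes therefore have the classes of
$[\cL'^{\otimes p}\to\cL]$ and $[\cL\to\cL'^{\otimes p}]$. Here $\cL$ and
$\cL'$ are line bundles, and the composite of the two maps is $p$ times a
unit. The sum of the two classes is that of $\cL/p\cL$, whose localized
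Chern character is $\spe(\ch\cL)$.

So the degree we want can be computed on $Y$. There $\cL$ is trivial,
because $K$ is constant. For $j\ge2$ we get zero. For $j=1$ we get a
multiple of the $p$-adic valuation of the degree of the quasi-isogeny. That
degree is $1$.
\end{proof}

The tautological classes modulo $I$ and the $c_i(\cP)$ with $i>a-r$ form
the cohomology ring of $\Gr(b,d)$. This ring is zero in degree $e$. So we
may write
\begin{equation}\label{eq:decomp}
c_1(\cN)^e\equiv\sum_{j=0}^{r-1}c_{a-r+1+j}(\cP)\,\theta_j\pmod I .
\end{equation}
For $b=1$ we can take $\theta_0=1$ and all other $\theta_j=0$.

\begin{proposition}\label{prop:bridge}
We have $\vol_{\theta_0}(\Lambda)=\frac{eb}{d}\vol(\Lambda)$. For each
positive definite Hermitian space $U$ of dimension $r$, there is
$c(U)\in\R_p$ such that every lattice $\Lambda\subseteq U$ satisfies
\[
\hgt(\Lambda)=\Int_p(\Lambda,\theta_0)+c(U)\vol(\Lambda)\quad\text{in }\R_p .
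\]
\end{proposition}

\begin{proof}
Let $h_i$ be the complete symmetric polynomials in the Chern roots
$t_1,\dots,t_b$ of $\cN$. Modulo $I$ we have $c_i(\cP)=h_i$. So
\eqref{eq:decomp} gives an identity of symmetric polynomials
\[
h_1^e=h_{d-b+1}\theta_0+\sum_{i>d-b+1}h_i\theta'_i .
\]
Apply $\nabla=\sum_k\partial/\partial t_k$, which satisfies
$\nabla h_i=(i+b-1)h_{i-1}$. In the cohomology of $\Gr(b,d)$ we get
$eb\,h_1^{e-1}=d\,h_{d-b}\theta_0$. The first claim follows from
\eqref{eq:mass}.

The definitions of $\hgt$, $\vol$, $\xi_{p,j}$ and $\Int_p$ make sense with
any $e$-cycle $Z$ on $\cZ(\Lambda)$ in place of the virtual class. Consider
\[
\varepsilon(Z)=\hgt(Z)-\Int_p(Z,\theta_0)
-\sum_{j>0}\deg_{\F_p}\bigl(\theta_j\cap\xi_{p,j}(Z)\bigr)\log p .
\]
For vertical $Z$ this vanishes, by \eqref{eq:decomp}.

Let $Z_1$ and $Z_2$ be horizontal components for two lattices
$\Lambda_1,\Lambda_2\subseteq U$. After Galois conjugation, they have
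geometric components with the same $A_0$. These are quotients of the
Hermitian domain of $U^\perp$ by commensurable groups. A compactified
common cover $Y$ is then as in Lemma~\ref{lem:isogeny}, with a
quasi-isogeny compatible with the two maps from $U$. Normalize $Z_i$ to be
the image of the cycle $Y$. Then
$\hgt(Z_2)-\hgt(Z_1)=\partial(c_1(\cN)^e)$.

We compute $\partial(c_{a-r+1+j}(\cP)\theta_j)$ using the two sections
$\sigma_{\Lambda_i}$. The finite parts give the classes $\xi_{p,j}$. On $Y$
the two frames differ by a constant matrix $\gamma\in\mathrm{GL}_r(F)$. So
the Archimedean parts differ by
\[
-\log|\det\gamma|^2\int_Yc_{a-r+j}(\cP)\,\theta_j .
\]
This is zero for $j>0$. For $j=0$ it is the change in the term
$\det\Lambda$ of $\Int_p$. Lemma~\ref{lem:isogeny} and \eqref{eq:decomp}
now give $\varepsilon(Z_1)=\varepsilon(Z_2)$.

Thus $\varepsilon(Z)=c(U)\vol(Z)$ for all $Z$. Apply this to the virtual
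class. The terms with $j>0$ vanish by Proposition~\ref{prop:split} and
Corollary~\ref{cor:small}.
\end{proof}

\section{Signature \texorpdfstring{$(n-1,1)$}{(n-1,1)}}\label{sec:ball}

In this section $p$ is inert, and $L$ is self-dual of signature $(n-1,1)$,
with $n\equiv2\pmod4$ and $n\ge6$. The rank $r$ now varies.

\subsection{Weighted cycles}

For a neat level $K\subseteq U(V)(\A_f^p)$, let $\cM_K^*$ be the minimal
compactification of $\cM_K$ over $\cO_{F,(p)}$
\cite[Theorem 7.2.4.1]{Lan13}. Its boundary is finite over the base. The
geometric components of $\cM_K$ have connected special fibers, because
$\oM_K$ is smooth and proper. The Hodge bundle agrees with $\cN^{-2}$ up to
torsion on the generic fiber, hence also integrally. So $\cN$ descends to a
$\Q$-line bundle on $\cM_K^*$.

Heights may be computed on $\cM_K^*$, after taking closures of cycles on
$\cM_K$. For vertical classes of positive dimension the closure is well
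defined, since the boundary of a fiber is finite.

Near a cusp, the metric is a power of the horospherical height $Y$.
Replacing $\log Y$ by smooth truncations gives smooth metrics, and the
height is the limit of the corresponding heights. The curvature forms of
these metrics are uniformly bounded by a multiple of the invariant K\"ahler
form, since $d\log Y$ is bounded. So dominated convergence applies to the
integrals below.

Let $T$ be positive definite of size $r\le n-1$ and integral at $p$. Let
$\varphi$ be a rational-valued, locally constant, compactly supported
function on the set of $x\in V(\A_f^p)^r$ with Gram matrix $T$. Weighting
$p$-integral quasi-homomorphisms by $\varphi$ gives a virtual cycle
$\cZ(T,\varphi)$ on $\cM_K$, for small $K$.

The functionals $\hgt(T,\varphi)\in\R_p$ and $\vol(T,\varphi)\in\Q$ are
invariant under $U(V)(\A_f^p)$. This group acts transitively on the tuples
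$x$, and the second functional is nonzero. Hence
\[
\hgt(T,\varphi)=h(T)\vol(T,\varphi)
\]
for some $h(T)\in\R_p$. Write $V=U\oplus W$, where $U$ has Gram matrix $T$.
Call $T$ \emph{admissible} unless $W$ is an isotropic plane.

\begin{proposition}\label{prop:ball}
For admissible $T$, the element $h(T)+w_p(T)\in\R_p$ depends only on the
size of $T$.
\end{proposition}

For $r=n-1$ this is Chen's theorem. We may scale $T$ by a square prime to
$p$ to make it integral. Subtract the Archimedean local theorem of
\cite{ChenII} from \cite[Theorem A(2)]{ChenI}, and use the geometric
Siegel--Weil formula of \cite{ChenIV}. The result is
\[
\vol(T)=-\mathcal A_T(0),\qquad\hgt(T)=\mathcal A'_T(0),\qquad
\mathcal A_T(s)=g(s)\prod_\ell W^*_{T,\ell}(s+\tfrac12),
\]
where $g(s)$ is independent of $T$. So $h(T)+w_p(T)=-g'(0)/g(0)$ in $\R_p$.
We continue by descending induction, and assume from now on that $d\ge2$.

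\subsection{Borcherds products}

Let $f=\sum_tc_tq^t$ be a weakly holomorphic form of weight $2-n$ for the
Weil representation of $\mathrm{SL}_2(\Z)$ on the Schwartz space
$S(V(\A_f^p))$. Assume that its coefficients are rational, and put
$k=c_0(0)$. After multiplying $f$ by an integer, there is a meromorphic
section $\Psi$ of $\cN^{-k}$ on $\cM_{K,\C}$ with divisor
$\sum_{t>0}\cZ(t,c_{-t})_\C$. Up to a constant, $-\log\|\Psi\|^2$ is the
regularized theta lift $\Theta(f)$ \cite{Bor98}; see also
\cite[\S1]{Kud03}.

Fix a prime $\ell\mid\Delta$. We say that $f$ is \emph{generic} for $x$ if
the following holds for every $x'$ in the support of some $c_{-t}$ with
$t>0$. The projection of $x'_\ell$ to $x_\ell^\perp$ is non-isotropic, and
if $d=3$, its orthogonal complement in $x_\ell^\perp$ is anisotropic.

\begin{lemma}\label{lem:generic}
Given $T_1$ and $T_2$ of size $r$, there are tuples $x_1,x_2$ with these
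Gram matrices, and a form $f$ with $k\ne0$ which is generic for both.
\end{lemma}

\begin{proof}
Fix $x'\in L$ of norm $1$. For any $x$, some vector of norm $1$ in $V_\ell$
satisfies the required condition. If $d\ne3$, take it in $x_\ell^\perp$. If
$d=3$, choose its projection first, and use the fact that $U_\ell$
represents every element. By Witt's theorem, we can choose $x_1$ and $x_2$
so that $x'$ satisfies the condition for both. The condition is open. Let
$\varphi_0$ be the characteristic function of a small neighborhood of
$\pm x'$ on which it holds.

Consider principal parts $\sum_ta_t\varphi_0q^{-t}$, with $t\equiv1$ modulo
a sufficiently divisible integer. By \cite[Theorem 3.1]{Bor99} and
\cite{McG03}, a rational principal part comes from some $f$ exactly when it
pairs to zero with all cusp forms of weight $n$. In that case $-k$ is its
pairing with the Eisenstein series. The relevant Eisenstein coefficients
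have size $\gg t^{n-1}$, while those of cusp forms are $O(t^{n/2})$. So we
can arrange that $k\ne0$.
\end{proof}

Let $f$ be generic for $x$. Choose $K$ fixing $f$, and let $\varphi$ be the
characteristic function of $Kx$. Below, $T'$ runs over the positive
definite matrices of size $r+1$ which are integral at $p$ and have upper
left block $T$. We write $\nu(T')=\vol(T',\varphi\otimes c_{-t})$, where
$t$ is the last diagonal entry, and $\nu=\vol(T,\varphi)$. By genericity,
the divisor of $\Psi$ meets $\cZ(T,\varphi)$ properly in the generic fiber,
and only admissible $T'$ occur.

\begin{lemma}\label{lem:geom}
There is $\beta(f)\in\R_p$, independent of $T$ and $x$, such that for
admissible $T$ we have $\sum_{T'}\nu(T')=-k\nu$ and
\[
\sum_{T'}\nu(T')h(T')+k\nu\,h(T)
+\int_{\cZ(T,\varphi)_\C}\Theta(f)\,c_1(\cN)^{d-1}=\beta(f)\,\nu .
\]
\end{lemma}

\begin{proof}
The divisor of $\Psi$ is defined over $F$, and the boundary of
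$\cM^*_{K,\C}$ has codimension at least $2$. So we can multiply $\Psi$ by a
locally constant function to define it over $F$. Since the special fibers
are connected, we can also arrange that its divisor on $\cM_K$ is
$\sum_t\cZ(t,c_{-t})$. Then $\Theta(f)+\log\|\Psi\|^2$ is locally constant.
Let $\beta(f)$ be its average over the connected components. It is well
defined in $\R_p$, by the product formula.

The cycle $\cZ(T,\varphi)$ has the same volume in each connected component,
because the determinant on $U(W)(\A_f)$ is surjective. The intersection of
$\mathrm{div}\,\Psi$ with $\cZ(T,\varphi)$ on $\cM_K$ is
$\sum_{T'}\cZ(T',\varphi\otimes c_{-t})$.

No further component appears on $\cM^*_K$. Such a component would have
dimension $d-1$ and lie in the boundary. This forces $d=2$ and the
component to be horizontal. But then $W$ is anisotropic, so
$\cZ(T,\varphi)_\C$ is compact. The two identities are now the usual
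induction formulas for the degree and for the height, applied to the
section $\Psi$. The required integrability of $\Theta(f)$ is recalled
below.
\end{proof}

\subsection{The integral}

We use Kudla's integral formula \cite[\S\S2--3]{Kud03}, whose unitary form
is in \cite[Chapter 3]{BH21}. Let $W$ have signature $(d-1,1)$, where
either $d\ge3$, or $d=2$ and $W$ is anisotropic. Let $g=\sum_tg_tq^t$ be
weakly holomorphic of weight $2-d$, with values in $S(W(\A_f))$. Let
$E(\tau,s;\cdot)$ be the weight $d$ Eisenstein series attached to $W$. We
normalize it so that $s=0$ is the Siegel--Weil point and the constant term
begins with $(\mathrm{Im}\,\tau)^s$. Then $\Theta(g)$ is integrable on the
Shimura variety of $U(W)$, with mean value
\begin{equation}\label{eq:Kudla}
\lim_{y\to\infty}\Bigl(\int_0^1E'\bigl(u+iy,0;g(u+iy)\bigr)\,du-g_0(0)\log y\Bigr).
\end{equation}
The Fourier coefficients of $E'$ with negative index do not contribute to
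the limit.

\begin{lemma}\label{lem:an}
There is $\gamma\in\R_p$, depending only on $n$ and $r$, such that for
admissible $T$,
\[
\int_{\cZ(T,\varphi)_\C}\Theta(f)\,c_1(\cN)^{d-1}
=\sum_{T'}\nu(T')\bigl(w_p(T')-w_p(T)+\gamma\bigr)\quad\text{in }\R_p .
\]
\end{lemma}

\begin{proof}
Use $x$ to identify $V(\A_f^p)$ with $(U\oplus W)(\A_f^p)$. On the Hermitian
domain of $W$, the theta kernel of $V$ is the product of those of $U$ and
$W$. So the mean of $\Theta(f)$ on $\cZ(T,\varphi)_\C$ is given by
\eqref{eq:Kudla}, with integrand
\[
\sum_{u\in U}q^{(u,u)}E'_u(\tau,0;f(\tau)).
\]
Away from $p$, the section defining $E_u$ comes from $f(u+\cdot)$. At $p$,
it is the average of the Siegel--Weil sections of $1_{L_p}(x_p(u)+\cdot)$
on $x_p^\perp$, over all $x_p\in L_p^r$ with Gram matrix $T$. Here we view
$x_p$ as an embedding $U_p\to V_p$.

The formula uses the standard extension in $s$ of this section. We may use
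any other holomorphic extension for which the corresponding vector in
$S(U_p)\otimes I_p(s)$ is fixed by $\mathrm{SL}_2(\Z_p)$, where $I_p(s)$ is
the principal series. This changes $\sum_uq^{(u,u)}E'_u$ by a holomorphic
modular form of weight $n$. (If $d=2$, holomorphy uses that $W$ is
anisotropic at some prime other than $p$.) Such a form pairs to zero with
$f$, by the residue theorem.

We choose the extension as follows. For an integer $j\ge0$, make the same
average with $L_p$ replaced by its sum with $j$ self-dual hyperbolic
planes. This gives an $\mathrm{SL}_2(\Z_p)$-fixed vector in
$S(U_p)\otimes I_p(j)$. It is determined by its value at the identity,
which sends $u$ to the probability that $x_p(u)$ is integral. That
probability is a ratio of representation densities times a power of $p$. It
is a rational function of $p^{-2j}$, regular at $j=0$, so it interpolates.

Let $\alpha_p(T,s)$ be the interpolated density. Let $T'$ be the Gram
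matrix of $(x,u+w)$, where $w\perp U$ and $(w,w)=t'>0$. At $s=j$, Fubini's
theorem computes the $t'$-th Whittaker integral at $p$ of our section as
\[
\gamma(W_p)\,|\det T|_p\,\frac{\alpha_p(T',s)}{\alpha_p(T,s)},
\]
where $\gamma(W_p)$ is the Weil index. By interpolation this holds for all
$s$.

At $s=0$, the term of the Eisenstein series with index $(u,t')$ equals
$\nu(T')/\nu$, by the geometric Siegel--Weil formula \cite[\S4]{Kud03}. Its
Archimedean factor tends, as $y\to\infty$, to a constant times
$\pi^st'^{\,d-1+s}/\Gamma(d+s)$. Its factors away from $p$ are
$L(2s+d,\eta^d)^{-1}$ times finitely many polynomials in $\ell^{-s}$, with
rational coefficients up to a constant factor. The derivatives of these
polynomials contribute zero in $\R_p$. Since $t'=\det T'/\det T$, the
derivative of this term is $(w_p(T')-w_p(T)+\gamma)\,\nu(T')/\nu$.

Finally consider the terms with $t'=0$. Their second parts decay like
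$y^{1-d}$. By genericity, only $u=0$ has a nonzero first part, namely
$ky^s$. Its derivative cancels the term $g_0(0)\log y$ in \eqref{eq:Kudla}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ball}]
Suppose that $h(T')+w_p(T')=\alpha$ for all admissible $T'$ of size $r+1$.
Lemmas~\ref{lem:geom} and \ref{lem:an} give
\[
-k\nu(\alpha+\gamma)+k\nu\bigl(h(T)+w_p(T)\bigr)=\beta(f)\,\nu .
\]
If $k\neq0$, then $h(T)+w_p(T)=\alpha+\gamma+\beta(f)/k$. By
Lemma~\ref{lem:generic}, one $f$ serves for any two given matrices $T$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Proposition~\ref{prop:split} and Corollary~\ref{cor:small}, only part
(1) at an inert prime remains. We may assume that $\Lambda$ is integral at
all primes, since otherwise $\cZ(\Lambda)$ is empty. With $X=(-p)^d$,
formula \eqref{eq:W} and the functional equation give
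\[
-w_p(\Lambda)=\bigl(v-2X\partial_X\log\Den(X,\Lambda_p)\bigr)\log p .
\]
Degrees over $\F_p$ are twice the degrees over $\overline\F_p$, summed over
the choices of $A_0$. These choices are permuted transitively by the Serre
tensor construction, so they contribute equally. By Lemma~\ref{lem:vol},
part (1) is therefore equivalent to
\begin{equation}\label{eq:target}
\delta(\Lambda)=C\cdot(v-X\partial_X)\Den(X,\Lambda_p).
\end{equation}

First let $L$ be as in Section~\ref{sec:ball}, with $n\ge2r+4$. Then
$d\geq3$, and $C\ne0$ because each $L_\ell$ represents every integral
lattice of rank $r$. By Propositions~\ref{prop:bridge} and \ref{prop:ball},
the two sides of \eqref{eq:target} differ by $c'\,C\Den(X,\Lambda_p)$,
where $c'$ is the same for all lattices in $\Lambda\otimes\Q$. Replace
$\Lambda_p$ by a maximal integral lattice. Then $v=0$ and $\Den=1$, or
$v=1$ and $\Den=1-X$. In both cases \eqref{eq:target} holds, by
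Corollary~\ref{cor:small}. So $c'=0$, and \eqref{eq:target} holds for these
$L$.

Now let $(\cM,\theta)$ be arbitrary. Choose $v+1$ varieties $\cM_i$ as in
the previous paragraph, of distinct dimensions, with $\theta_i=1$. The
numbers $X_i$ are distinct and $C_i\ne0$. By Lagrange interpolation, there
are $\mu_i\in\Q$ such that
\[
C\,P(X)=\sum_i\mu_iC_iP(X_i)
\]
for every polynomial $P$ of degree at most $v$. This applies to all Siegel
series of valuation at most $v$. Theorem~\ref{thm:universal} therefore
gives $\delta(\Lambda)=\sum_i\mu_i\delta_i(\Lambda)$. Now use
\eqref{eq:target} for each $\cM_i$, and take
$P=(v-X\partial_X)\Den(X,\Lambda_p)$. This gives \eqref{eq:target} for
$\cM$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:global}]
For self-dual $L$, the product $(\det T)^d\prod_\ell\alpha_\ell(T,L)$ is a
constant multiple of $E^*_{T,f}(s_0)$. So the first identity follows from
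\eqref{eq:mass}. The constant $C_\theta$ is a nonzero multiple of
$\int_{\Gr(b-1,d-1)}\theta$. For the second identity, sum
Theorem~\ref{thm:A}(1) over $p\nmid\Delta$. The derivative of the factor at
a prime $p\mid\Delta$ contributes an element of $\Q\cdot\log p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Proposition~\ref{prop:bridge} and Theorem~\ref{thm:A}(1) give
\[
\frac{\hgt(\Lambda)}{\vol(\Lambda)}+\frac{eb}{d}\,w_p(\Lambda)=c(U)
\quad\text{in }\R_p
\]
for each $p\nmid N$. So for two lattices in $U$, the difference of the
numbers in the theorem vanishes in $\R_p$ for every $p\nmid N$. The
logarithms of the primes are linearly independent over $\Q$. Hence this
difference lies in $\sum_{p\mid N}\Q\cdot\log p$.
\end{proof}

\end{document}
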